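\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{propos}[subsection]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rfrak}{\mathfrak r}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\vare}{\varepsilon}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\title{An explicit exponent in the effective Oppenheim conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a numerical exponent in the Oppenheim conjecture for individual ternary forms: any $\kappa<2/89$ for irrational algebraic forms, and any $\kappa<1/67$, along a sequence of scales, for all irrational forms. The proof combines decoupling for the moment curve with a closing lemma based on traces.
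\end{abstract}

\maketitle

\section{Introduction}

Our main result is the theorem below. We identify a quadratic form with its symmetric matrix. The letter $P$ always denotes a nonsingular integral form whose entries have no common factor. We put $\bar P=(\det P)^{-1/3}P$. The \emph{level} $m(P)$ is the least positive integer $m$ for which $mP^{-1}$ is integral.

\begin{thm}\label{thm: main}
Fix $0<\vare\leq1$ and an indefinite ternary form $Q$ of determinant $1$. If $\delta>0$ is small enough in terms of $\vare$ and a bound for $\norm Q$, and $T\geq\delta^{-89/2-\vare}$, then one of the following is true.
\begin{enumerate}
\item Whenever $|s|\leq\delta^{-2}$, some primitive $v\in\Z^3$ with $\norm v\leq T$ satisfies
\[
|Q(v)-s|\leq\delta .
\]
\item Some $P$ with $m(P)\leq\delta^{-90-\vare}$ and $\norm P\leq\delta^{-60-\vare}$ satisfies
\[
m(P)\norm{Q-\bar P}\leq\delta^{-89-\vare}\,T^{-2}.
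\]
\end{enumerate}
\end{thm}

The factor $m(P)$ in (2) is just what is needed to apply Roth's theorem.

\begin{coro}\label{cor}
Let $Q$ be a nondegenerate indefinite ternary form which is not a multiple of an integral form. Call $T$ $\kappa$-\emph{good} if for every $|s|\leq T^{2\kappa}$ some primitive $v\in\Z^3$ with $\norm v\leq T$ satisfies $|Q(v)-s|\leq T^{-\kappa}$.
\begin{enumerate}
\item If $Q$ has algebraic coefficients and $0<\kappa<2/89$, then every large $T$ is $\kappa$-good.
\item If $0<\kappa<1/67$, there are arbitrarily large $\kappa$-good $T$. In particular, $0<|Q(v)|<\norm v^{-1/68}$ for infinitely many $v\in\Z^3$.
\end{enumerate}
\end{coro}

The Oppenheim conjecture was proved by Margulis \cite{Ma}, and a logarithmic rate by Lindenstrauss and Margulis \cite{LM}. The polynomial rate is due to Lindenstrauss, Mohammadi, Wang and Yang \cite[Thm.~1.1]{LMWY1}. They show that, for $T\geq R^A$, the values of $Q$ are $R^{-\kappa}$-dense in $[-R^\kappa,R^\kappa]$ unless $\norm{Q-\bar P}\leq R^A(\log T)^AT^{-1}$ for some $P$ with $\norm P\leq R$. In \cite{LMWY2} they replace $T^{-1}$ by $T^{-2}$ and also count solutions. Neither paper gives a value for $A$ or $\kappa$, and we know of no earlier numerical exponent valid for all irrational algebraic ternary forms. With $\delta=R^{-1/61}$ and $\vare=1/2$, Theorem~\ref{thm: main} gives their density statement with $\kappa=1/61$, for all $T\geq R$, and with error $R^{3/2}T^{-2}$, free of logarithms.

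The exponent $2/89$ is far from the expected one. For fixed $s$ one expects every $\kappa<1$, as is known for $s=0$ and almost every $Q$ \cite{GK}. We do not prove this. For $\mathsf x_1^2+\mathsf x_2^2-\alpha\mathsf x_3^2$ it would give $\min_{1\leq z\leq T}\operatorname{dist}(\alpha z^2,\Z)\ll T^{-1+\vare}$, which to our knowledge is open.

The proofs in \cite{LMWY1,LMWY2} increase the dimension of a piece of orbit until it equidistributes. We argue in the opposite direction, and show that the forms violating (1) lie in a very small set. Let $\cM$ be the $5$-dimensional manifold of indefinite ternary forms of determinant $1$.

\begin{thm}\label{thm: cover}
Let $\cK\subset\cM$ be compact, let $0<\vare\leq1$, let $\delta$ be small in terms of these, and let $|s|\leq\delta^{-2}$. Write $B(T)$ for the set of $Q\in\cK$ such that $|Q(v)-s|>\delta$ for all primitive $v\in\Z^3$ with $\norm v\leq T$. If $\delta^{-2}\leq T\leq\delta^{-100}$, then $B(T)$ is covered by balls of radii $\rho_i\geq\delta T^{-2}$ with
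\[
\sum\rho_i\leq\delta^{-14-\vare}\,T^{-2}.
\]
\end{thm}

If $T$ is allowed to be a large power of $R$, the arithmetic of integral forms turns Theorem~\ref{thm: main} into a much stronger relation between density and height.

\begin{thm}\label{thm: 58}
There is an absolute constant $A$ with the following property. Let $0<\kappa<5/8$ and $Q\in\cM$, let $R$ be large in terms of $\kappa$ and a bound for $\norm Q$, and let $T\geq R^A$. Then one of the following is true.
\begin{enumerate}
\item Whenever $|s|\leq R$, some primitive $v\in\Z^3$ with $\norm v\leq T$ satisfies $|Q(v)-s|\leq R^{-\kappa}$.
\item Some $P$ with $\norm P\leq R$ satisfies $\norm{Q-\bar P}\leq R^{90}T^{-2}$.
\end{enumerate}
\end{thm}

The power $T^{-2}$ is optimal, and the statement is false for $\kappa>1$. Any value $\kappa>5/8$ would lower Burgess' exponent $1/4$ for the longest run of quadratic nonresidues modulo a prime. We check these remarks in \S\ref{sec: rest}.

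\section{The steps of the proof}

If (1) of Theorem~\ref{thm: main} fails for $Q$, then it fails, with a smaller $T$, for many bounded forms equivalent to $Q$. Theorem~\ref{thm: cover} confines these to about $\delta^{-15}$ small balls. A closing lemma shows that they are too well separated for this, unless (2) holds.

\subsection*{Notation and preliminaries}
Implied constants may depend on $\vare$ and on the compact sets involved. Matrices carry the operator norm. Let $G=\mathrm{SL}_3(\R)$ and $\Gamma=\mathrm{SL}_3(\Z)$, and write $Q\circ g=g\tp Qg$. Put
\[
Q_0=2\mathsf x_1\mathsf x_3-\mathsf x_2^2,\qquad a_t=\operatorname{diag}(e^t,1,e^{-t}),\qquad
u_r=\begin{pmatrix}1&r&r^2/2\\0&1&r\\0&0&1\end{pmatrix}.
\]
Then $\cM=Q_0\circ G$, and $H=\mathrm{SO}(Q_0)^\circ$ contains $a_t$, $u_r$ and $u^-_r=u_r\tp$.

Let $p(x)=(x^2/2,x,1)\tp$. For a form $w$ and $h\in H$, put $h\cdot w=w\circ h^{-1}$ and $w[x]=w(p(-x))$. The map $w\mapsto w[\,\cdot\,]$ has kernel $\R Q_0$. It identifies the $H$-invariant space $\rfrak=\{w:\tr(Q_0w)=0\}$ with the polynomials of degree at most $4$, and
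\begin{equation}\label{eq: action}
(a_tu_r\cdot w)[x]=e^{2t}\,w[r+e^{-t}x].
\end{equation}
For $w'\in\rfrak$ we have $\det(aQ_0+w')=a^3+O(|a|\norm{w'}^2+\norm{w'}^3)$. Hence
\begin{equation}\label{eq: norm}
\norm w\asymp\max_{0\leq x\leq1}|w[x]|\qquad\text{if }\det(Q_0+w)=1 .
\end{equation}

Let $P^*=m(P)P^{-1}$. The elementary divisors of $P$ are $1,d,m(P)$ with $d\mid m(P)$. So, for bounded $\bar P$,
\begin{equation}\label{eq: level}
\norm P\asymp|\det P|^{1/3}\leq m(P)^{2/3},\qquad\norm P\norm{P^*}\asymp m(P).
\end{equation}
If $\bar P_1\neq\bar P_2$ are bounded, their distance is $\gg(\norm{P_1}\norm{P_2})^{-1}$, because $P_1,P_2$ are non-proportional integer vectors. Passing to inverses, it is also $\gg(\norm{P_1^*}\norm{P_2^*})^{-1}$. Therefore
\begin{equation}\label{eq: sep}
\norm{\bar P_1-\bar P_2}\gg\bigl(m(P_1)m(P_2)\bigr)^{-1/2}.
\end{equation}
For $g\in G$ we put
\[
q_P(g)=m(P)\norm{\bar P\circ g^{-1}-Q_0}.
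\]
Then $q_{P\circ\gamma}(g\gamma)=q_P(g)$ for $\gamma\in\Gamma$, and $q_P(g)\leq\norm h^2q_P(hg)$ for $h\in H$.

We use the nondivergence theorem of Kleinbock and Margulis \cite[Thm.~5.2]{KM} in the following form. For $g$ in a compact set and $t\geq0$,
\begin{equation}\label{eq: KM}
\bigl|\{r\in[0,1]:a_tu_rg\Z^3\text{ has a nonzero vector of norm}<\vartheta\}\bigr|\ll\vartheta^{1/2},
\end{equation}
and the implied constant is absolute once $t$ is large. For an integer $L$ let $\cI_L=\{0,1/L,\dots,1-1/L\}$. Since $a_tu_{r+\theta e^{-t}}=u_\theta a_tu_r$, we can fix a compact $\Omega\subset G$ with the following property.

\smallskip
\noindent(ND) \emph{For $g$ in any given compact set and $t$ large, $a_tu_rg\in\Omega\Gamma$ for all $r\in[0,1]$ outside a set of measure $1/100$. If $e^t=L$ is an integer, this also holds for at least $3L/4$ points $r\in\cI_L$.}
\smallskip

Suppose that $g$ is bounded and $g'=a_tu_rg\gamma\in\Omega$, with $r\in[0,1]$ and $\gamma\in\Gamma$. Then $Q_0\circ g'=(Q_0\circ g)\circ\gamma$ and $\norm{\gamma^{\pm1}}\ll e^t$. Moreover $g,t,\gamma$ determine $r$ up to $O(e^{-t})$.

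\subsection*{The decoupling estimate}
We need the theorem of Bourgain, Demeter and Guth \cite{BDG}, see \cite[Thm.~1.2 and \S3]{GLYZ}. Let $k\in\{2,3,4\}$. Suppose that, for $1\leq i\leq N$, the spectrum (Fourier support) of $f_i:\R^k\to\mathbb C$ lies within $O(N^{-k})$ of the arc $\{(y,\dots,y^k):i-1\leq Ny\leq i\}$. Then
\begin{equation}\label{eq: BDG}
\Bigl\|\sum f_i\Bigr\|_{20}^{20}\ll N^{19-k(k+1)/2+\vare}\sum\norm{f_i}_{20}^{20}.
\end{equation}
This is $\ell^2$ decoupling in $L^{k(k+1)}$, followed by H\"older's inequality and interpolation with $L^\infty$.

We identify $\rfrak$ with its dual through the $H$-invariant pairing $\tr(Q_0wQ_0\xi)$. Define $\xi_j(r)$ by $\xi[x]=\sum_{j=0}^4\xi_j(r)(x-r)^j$. The next lemma decomposes frequencies in the manner of Gan, Guo and Wang \cite{GGW}. Related estimates, deduced from \cite{GGW}, appear in \cite{LMWY2,LO}.

\begin{lemma}\label{lem: dec}
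Let $L$ be a power of $2$ and $L^{-2}\leq\lambda\ll L^2$. For $r\in\cI_L$, let $F_r$ be a Schwartz function on $\rfrak$ on whose spectrum $\norm\xi\asymp\lambda$ and $|\xi_j(r)|\ll L^{j-2}$ for all $j$. Then
\[
\Bigl\|\sum F_r\Bigr\|_{20}^{20}\ll L^{17+\vare}\lambda^{-4}\sum\norm{F_r}_{20}^{20}.
\]
\end{lemma}

\begin{proof}
Let $N\asymp L^\vare$ be a power of $2$. It suffices to prove the bound with an extra factor $N^{O(1)}$, the exponent being absolute.

Apply a smooth partition of unity to each of the five coordinates $\xi_j(r)$. There are $O((N^{10}\log L)^5)$ pieces, and the multipliers have bounded $L^1$ kernels. So we may assume that there are numbers $c_0,\dots,c_4$, independent of $r$, with
\[
|\xi_j(r)-c_j|\leq N^{-10}|c_j|+L^{-20}\qquad\text{on the spectrum of }F_r .
\]
Put $\mu(\omega)=\max_j|c_j|\omega^j$. Unless all $F_r$ vanish, $\mu(1)\asymp\lambda$ and $\mu(1/L)\ll L^{-2}$. Also $\mu(\omega)\gg L^{-6}$ for $\omega\geq1/L$.

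For an interval $I$ put $F_I=\sum_{r\in I}F_r$. Let $\omega=N^{-i}\geq N/L$, and divide a dyadic interval $I=[r_0,r_0+\omega)$ into $N$ equal intervals $J$. Call $\omega$ \emph{regular} if there is $k$ with $|c_j|\omega^j\leq N^{-10}\mu(\omega)$ for all $j\neq k$. We claim that then
\begin{equation}\label{eq: step}
\norm{F_I}_{20}^{20}\ll N^{25+\vare}\Bigl(\frac{\mu(\omega/N)}{\mu(\omega)}\Bigr)^4\sum_J\norm{F_J}_{20}^{20}.
\end{equation}
As $\mu(\omega/N)\geq N^{-k}\mu(\omega)$, it is enough to obtain the factor $N^{25-4k+\vare}$. For $k\leq1$ this follows from H\"older's inequality, which gives $N^{19}$. Let $k\geq2$. For $r=r_0+\omega y\in I$ and $\xi$ in the spectrum of $F_r$ we have, coefficient by coefficient,
\[
\frac{\xi[r_0+\omega x]}{c_k\omega^k}=(x-y)^k+O(N^{-10}).
\]
The coefficients of $1,x,\dots,x^{k-1}$ on the left are linear coordinates of $\xi$. They lie within $O(N^{-10})$ of a fixed linear image of $(y,\dots,y^k)$. Apply \eqref{eq: BDG} in the $k$ dual variables and integrate over the others. This proves the claim, since $k(k+1)/2\geq4k-6$.

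If $\omega$ is not regular, the ratio of two of the numbers $|c_j|\omega^j$ lies in $[N^{-10},N^{10}]$. Each such ratio changes by a factor at least $N$ from one $\omega$ to the next, so there are at most $210$ irregular $\omega$. For them, H\"older's inequality gives \eqref{eq: step} with an extra factor $N^{10}$. A last incomplete step, down to length $1/L$, also costs $N^{O(1)}$. Multiplying over the $O(1/\vare)$ steps gives the factor
\[
N^{O(1)}L^{25}\bigl(\mu(1/L)/\mu(1)\bigr)^4\ll N^{O(1)}L^{17}\lambda^{-4}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem: linear}
Let $L$ be a large power of $2$, and put $h_r=a_{\log L}u_r$. For $r\in\cI_L$ let $A_r\subset\rfrak$ be a union of $n_r$ balls of radius $\rho$, and put $n=L^{-1}\sum n_r$. The set of $w$ such that $h_r\cdot w\in A_r$ for at least $L/K$ values of $r$ is covered by finitely many balls of radii $\rho_i\gg L^{-2}\rho$, with
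\[
\sum\rho_i^5\ll K^{20}L^{\vare}n\rho^5\qquad\text{and}\qquad\sum\rho_i\ll K^{20}L^{\vare-2}n\rho .
\]
\end{lemma}

\begin{proof}
By scaling, assume $\rho=1$. Fix a Schwartz function $\phi\geq0$ with compact spectrum which is at least $1$ on the ball of radius $2$. Let $f_r$ be the sum of its translates to a maximal $1$-separated set of centers of the balls in $A_r$. Put $F_r(w)=f_r(h_r\cdot w)$ and $F=\sum F_r$. Then $\norm{F_r}_{20}^{20}\ll n_r$, and $F\geq L/K$ on the set in question. By \eqref{eq: action}, every $\xi$ in the spectrum of $F_r$ satisfies $\xi[x]=L^{-2}\xi'[L(x-r)]$ with $\xi'$ bounded. Thus $|\xi_j(r)|\ll L^{j-2}$.

Write $F=\sum\Delta_\lambda F$ as a sum of Littlewood--Paley pieces, with $\lambda$ dyadic and $L^{-2}\leq\lambda\ll L^2$. The first piece collects all frequencies $\ll L^{-2}$. H\"older's inequality and Lemma~\ref{lem: dec} give
\[
\norm{\Delta_\lambda F}_{20}^{20}\ll L^{20+\vare}n\min(1,L^{-2}\lambda^{-4});
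\]
for the first piece only the former is needed.

At each point of our set, $|\Delta_\lambda F|\gg L/(K\log L)$ for some $\lambda$. By the Plancherel--P\'olya inequality, the sum of $|\Delta_\lambda F|^{20}$ over a $\lambda^{-1}$-separated set is $\ll\lambda^5\norm{\Delta_\lambda F}_{20}^{20}$. So the points belonging to $\lambda$ are covered by
\[
\ll K^{20}L^{2\vare}n\min(\lambda^5,\lambda L^{-2})
\]
balls of radius $\lambda^{-1}$. Sum over $\lambda$ and rename $\vare$.
\end{proof}

\subsection*{Shrinking the exceptional set}
We now prove Theorem~\ref{thm: cover}. Enlarging $\Omega$ and $\cK$, we may assume that $\cK$ is the closed $1$-neighborhood of $Q_0\circ\Omega$ in $\cM$. Observe that
\begin{equation}\label{eq: inherit}
Q\in B(T),\quad\gamma\in\Gamma,\quad Q\circ\gamma\in\cK\quad\Longrightarrow\quad Q\circ\gamma\in B(T/\norm\gamma).
\end{equation}

\begin{lemma}\label{lem: shrink}
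There is $C_0\geq1$ with the following property. Let $L$ be a large power of $2$. Suppose $B(T)$ is covered by finitely many balls whose radii $\rho_i\leq L^{-5}$ take at most $K$ values. Then $B(C_0LT)$ is covered by finitely many balls of radii $\rho_i'\gg L^{-2}\min_j\rho_j$, with
\[
\sum\rho_i'^{\,5}\ll K^{20}L^\vare\sum\rho_i^5\qquad\text{and}\qquad\sum\rho'_i\ll K^{20}L^{\vare-2}\sum\rho_i .
\]
\end{lemma}

\begin{proof}
Doubling the radii, assume that the balls $D_i$ have centers $Q_i\in\cK$. For bounded $g$, the map
\[
\Phi_g(w)=\det(Q_0+w)^{-1/3}(Q_0+w)\circ g
\]
is a bi-Lipschitz chart from a fixed small ball in $\rfrak$ onto a neighborhood of $Q_0\circ g$ in $\cM$. Take a maximal $L^{-3}$-separated set of forms $Q_0\circ g_c\in\cK$, with $g_c$ bounded. The sets $\Phi_{g_c}(W)$ cover $\cK$, where $W\subset\rfrak$ is a ball of radius $O(L^{-3})$ about $0$.

Call $(c,r)$, with $r\in\cI_L$, \emph{admissible} if $g'=h_rg_c\gamma\in\Omega$ for some $\gamma\in\Gamma$, and fix such a $\gamma=\gamma_{c,r}$. By (ND), each $c$ has at least $3L/4$ admissible $r$. In these charts $\gamma$ acts linearly:
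\[
\Phi_{g_c}(w)\circ\gamma=\Phi_{g'}(h_r\cdot w).
\]
For $w\in W$ we have $\norm{h_r\cdot w}\ll L^{-1}$, so this form lies in $\cK$. If $\Phi_{g_c}(w)\in B(C_0LT)$ and $C_0$ is large, it lies in $B(T)$ by \eqref{eq: inherit}. Hence there is a radius $\rho$ such that, for at least $L/(2K)$ values of $r$, it lies in a ball $D_i$ with $\rho_i=\rho$.

Let $n_{c,r,\rho}$ be the number of balls $D_i$ of radius $\rho$ that meet $\Phi_{g_c}(W)\circ\gamma_{c,r}$; it is $0$ for inadmissible pairs. Their preimages under $\Phi_{g'}$ lie in balls of radius $O(\rho)$. Apply Lemma~\ref{lem: linear} for each $c$ and $\rho$, intersect the resulting balls with $W$, and map them to $\cM$ by $\Phi_{g_c}$. This gives the required cover, provided each $D_i$ is counted by only $O(L)$ pairs $(c,r)$.

Suppose $D_i$ is counted by $(c,r)$, and let $\gamma=\gamma_{c,r}$. Since $\rho_i\ll L^{-5}$,
\begin{equation}\label{eq: near}
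\norm{Q_i\circ\gamma^{-1}-Q_0\circ g_c}\ll L^{-3}.
\end{equation}
Write $Q_i=Q_0\circ g_i$ with $g_i$ bounded. Then $\gamma^{-1}=g_i^{-1}hg''$, where $g''$ is bounded, $h\in\mathrm{SO}(Q_0)$ and $\norm h\ll L$. The set of such $h$ has volume $O(L)$, and is covered by $O(L)$ left translates of a fixed compact set. As $\Gamma$ is discrete, each translate accounts for $O(1)$ elements $\gamma$. Finally, $\gamma$ leaves $O(1)$ choices for $c$ by \eqref{eq: near}, and then $O(1)$ choices for $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: cover}]
Let $L\asymp\delta^{-\vare/400}$ be a power of $2$. Put $S=\delta^{-1}L^{30}$ and $\rho=\delta S^{-2}/2$. We first cover $B(S)$.

The set $E=\{x\in\R^3:\norm x\leq cS,\ |Q_0(x)-s|\leq\delta/2\}$, with $c$ a small constant, has volume $\gg\delta S=L^{30}$, because $|s|=o(S^2)$. By Rogers' second moment formula \cite{Ro}, the number of primitive vectors of a random unimodular lattice in $E$ has mean $\operatorname{vol}(E)/\zeta(3)$ and variance $O(\operatorname{vol}E)$. So the lattices with no primitive vector in $E$ have measure $O(L^{-30})$. If $g$ is bounded and $Q_0\circ g$ is within $\rho$ of $B(S)$, then $g\Z^3$ is such a lattice. Comparing volumes, $B(S)$ is covered by $O(\rho^{-5}L^{-30})$ balls of radius $2\rho$.

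Choose $j$ with $S(C_0L)^j\leq T<S(C_0L)^{j+1}$, so that $j\ll1/\vare$. Apply Lemma~\ref{lem: shrink} $j$ times, rounding the radii up to powers of $2$; thus $K\ll\log L$. We use the lemma with a parameter so much smaller than $\vare$ that the product of all losses is at most $L$. At every stage $\sum\rho_i^5\ll L^{-29}$, so the hypothesis $\rho_i\leq L^{-5}$ persists. We end with a cover of $B(T)$ satisfying
\[
\rho_i\gg\rho L^{-2j}\gg\delta T^{-2},\qquad
\sum\rho_i\ll L\rho^{-5}\cdot\rho L^{-2j}\ll L^{303}\delta^{-14}T^{-2}.
\]
Enlarging the radii by a constant factor completes the proof.
\end{proof}

\subsection*{Separation of equivalent forms}
We first move away from integral forms of small level, using the linearization method of Dani and Margulis \cite{DM}.

\begin{propos}\label{prop: avoid}
Let $g$ lie in a compact set, let $t$ be large, and let $M\geq2$. Suppose that $q_P(g)\geq e^{-2t}$ whenever $m(P)\leq M$. Then there are $r\in[0,1]$ and $\gamma\in\Gamma$ such that $g'=a_tu_rg\gamma\in\Omega$, and $q_P(g')\gg(\log M)^{-4}$ whenever $m(P)\leq M$.
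\end{propos}

\begin{proof}
Identify $P$ with $-P$. For $m(P)\leq M$ let $f_P(r)=q_P(a_tu_rg)$. This is the norm of a matrix of polynomials of degree at most $4$ in $r$. By \eqref{eq: action} and \eqref{eq: norm}, $\max_{[0,1]}f_P\geq c_0$ for a small constant $c_0$. Hence $\sup_If_P=c_0$ on each component $I$ of $\{r\in[0,1]:f_P(r)<c_0\}$, and Remez' inequality gives
\[
|\{r\in I:f_P(r)<\vartheta\}|\ll\vartheta^{1/4}|I|.
\]

Let $E=\{r:a_tu_rg\notin\Omega\Gamma\}$, so $|E|\leq1/100$. Discard the components $I$ with $|I\cap E|\geq|I|/2$. Their union has measure at most $4|E|$, since a finite family of intervals has a subfamily with the same union and multiplicity at most $2$.

Let $r\notin E$. If $c_0$ is small, \eqref{eq: sep} shows that at most one $P$ with level in a given range $[m,2m)$ has $f_P(r)<c_0$. So the sets $I\setminus E$ belonging to this range are disjoint, and the remaining components in this range have total length at most $2$. There are $O(\log M)$ dyadic ranges. Thus, if $\vartheta$ is a small multiple of $(\log M)^{-4}$, some $r\notin E$ has $f_P(r)\geq\vartheta$ for all $P$ under consideration.
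\end{proof}

The next lemma is a case of the classification of spaces of singular matrices, cf.\ \cite{EH}.

\begin{lemma}\label{lem: singular}
Let $\cY$ be a $3$-dimensional space of real $3\times3$ matrices, sufficiently close to $\mathfrak{so}(Q_0)$, on which $\tr$ and $\det$ vanish. Then $\cY=\mathfrak{so}(Q')$ for a unique $Q'$ of determinant $1$, and $Q'\to Q_0$ as $\cY\to\mathfrak{so}(Q_0)$.
\end{lemma}

\begin{proof}
Parametrize $\cY$ linearly by $Y(y)$, $y\in\R^3$. The matrix $\adj Y(y)$ has quadratic entries and rank at most one. By unique factorization it equals $k(y)k'(y)\tp$, where $k,k'$ are vectors of homogeneous polynomials whose degrees add up to $2$.

For $\mathfrak{so}(Q_0)$, suitably parametrized, the adjugate is $Q_0yy\tp$. As $y$ varies, its columns span $\R^3$, and so do its rows. This persists for $\cY$. Hence $k$ and $k'$ are both linear and $k$ is bijective, and we may assume $k(y)=y$.

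Now $Y(y)y=0$, so $Y(y)z=A(y\times z)$ for some matrix $A$. It is symmetric because the traces vanish. It is invertible because the images of the $Y(y)$ span $\R^3$. Thus $\cY=\mathfrak{so}(A^{-1})$. The multiples of $A^{-1}$ are the only solutions of the linear system $Y\tp Q'+Q'Y=0$, $Y\in\cY$, which gives uniqueness and continuity.
\end{proof}

We come to the closing lemma. Statements of this type, with unspecified exponents, are used in \cite{EMV,LMWY2}. The point here is the exponent $4$.

\begin{propos}\label{prop: closing}
Let $T=e^t$ be a large power of $2$ and let $g\in\Omega$. Suppose that $q_P(g)\geq T^{-\vare}$ whenever $m(P)\leq T^{6+\vare}$. Then there is $\cR\subset\cI_T$ with $\#\cR\geq T/2$, and for $r\in\cR$ there is $\gamma_r\in\Gamma$ with $g_r=a_tu_rg\gamma_r\in\Omega$, such that every ball of radius $\eta\geq T^{-4}$ contains $Q_0\circ g_r$ for only $O(\eta T^{4+2\vare})$ values $r\in\cR$.
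\end{propos}

\begin{proof}
Let $\cR$ consist of the $r\in\cI_T$ such that $a_tu_rg\in\Omega\Gamma$, and such that for every $\tau\in(\log2)\Z\cap[0,t]$ all nonzero vectors of $a_\tau u_rg\Z^3$ have norm at least $t^{-3}$. By (ND) and \eqref{eq: KM}, $\#\cR\geq T/2$. We may assume $\eta T^{4+2\vare}\leq T$. Below, $o(1)$ refers to $T\to\infty$.

\smallskip
\emph{Step 1: five well separated elements.}
Divide the $r$ counted by a given ball into $O(1)$ classes, in each of which the $g_r$ are close to one of them, say $g_\circ$. In such a class $Q_0\circ g_rg_\circ^{-1}=Q_0+O(\eta)$, and so
\[
g_r=u_{b_r}a_{d_r}u^-_{z_r}\,e_r\,g_\circ,\qquad|b_r|,|d_r|,|z_r|<1,\quad e_r=1+O(\eta).
\]
Subdivide so that $r$ lies in a dyadic interval $I_0$ with $|I_0|\asymp(\eta T^{4+\vare})^{-1}$, and $z_r$ lies in a dyadic interval $J_0$ of length $1$. It suffices to show that each resulting class $S$ has fewer than $T^\vare$ elements. Suppose not.

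For dyadic intervals $I\subset I_0$ and $J\subset J_0$ with $|I||J|\geq1/T$, put $S(I,J)=\{r\in S\cap I:z_r\in J\}$. Choose $I,J$ to maximize $\#S(I,J)/(|I||J|)^{\vare/4}$. Then $\#S(I,J)\geq T^{3\vare/4}$. Write
\[
|I|=e^{-\tau},\qquad|J|=e^{-\sigma},\qquad T'=e^{t'}=T|I||J|,\qquad\eta'=\eta|J|^{-2}.
\]
Note that
\begin{equation}\label{eq: small}
\eta'T'^{\,4}\leq\eta T^4|I|^4\ll T^{-2\vare}|I|^2 .
\end{equation}
Fix $r_*\in S(I,J)$, and put $z_*=z_{r_*}$ and $\tilde g=a_\tau u_{r_*}g$. For $r\in S(I,J)$, the commutation relations give
\begin{equation}\label{eq: beta}
\beta_r:=\tilde g\gamma_rg_\circ^{-1}u^-_{-z_*}a_\sigma=u_{x_r}\,a_{d_r-t'}\,u^-_{y_r}\,\bigl(1+O(\eta')\bigr),
\end{equation}
where $x_r=e^\tau(r_*-r+b_r/T)$ and $y_r=e^\sigma(z_r-z_*)$ are bounded.

The matrices $\beta_r\beta_{r_*}^{-1}=\tilde g\gamma_r\gamma_{r_*}^{-1}\tilde g^{-1}$ have norm $O(T'^{\,2})$. By the definition of $\cR$, the coset $\tilde g\Gamma$ contains an element of norm $t^{O(1)}$. Since $r\mapsto\gamma_r$ is $O(1)$-to-one, $\#S(I,J)\ll(tT')^{O(1)}$. Hence $T'\to\infty$.

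Let $K$ be a power of $2$ with $K^{\vare/4}>24$. By maximality, replacing $I$ or $J$ by a dyadic subinterval $K$ times shorter retains less than $1/24$ of $S(I,J)$. Choosing successively, and avoiding six such strips for each earlier choice, we find five elements of $S(I,J)$ with $|x_i-x_j|\gg1$ and $|y_i-y_j|\gg1$ for $i\neq j$. We index them by $1,\dots,5$.

\smallskip
\emph{Step 2: an exact orthogonal group.}
For $i\neq j$ put
\[
\alpha_{ij}=\beta_i\beta_j^{-1}\in\tilde g\Gamma\tilde g^{-1},\qquad Y_{ij}=\alpha_{ij}-\alpha_{ji},\qquad Z_{ij}=\alpha_{ij}+\alpha_{ji}.
\]
By \eqref{eq: beta}, $\alpha_{ij}$ is within $O(\eta'T'^{\,2})$ of an element of $H$ of norm $O(T'^{\,2})$, and $\alpha_{ji}$ is equally close to its inverse. An element of $H$ has the same trace as its inverse. So the integers
\[
\tr\alpha_{ij}-\tr\alpha_{ji}\qquad\text{and}\qquad\tr(\alpha_{ij}\alpha_{kl})-\tr(\alpha_{ji}\alpha_{lk})
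\]
are $O(\eta'T'^{\,4})$, and vanish by \eqref{eq: small}. The first identity says that $\alpha_{ij}$ has the eigenvalue $1$. Therefore
\begin{equation}\label{eq: identities}
\tr Y_{ij}=\det Y_{ij}=0\qquad\text{and}\qquad\tr(Y_{ij}Z_{kl})=0 .
\end{equation}

Put $p_i=p(x_i)$; any three of these vectors are independent. We have $h^{-1}=Q_0h\tp Q_0$ for $h\in H$, and $p(y)\tp Q_0p(y')=(y-y')^2/2$. So \eqref{eq: beta} gives
\begin{equation}\label{eq: asymp}
\beta_i=T'e^{-d_i}\bigl(p_i\,p(y_i)\tp+o(1)\bigr),\qquad\alpha_{ij}=c_{ij}\bigl(p_ip_j\tp Q_0+o(1)\bigr),
\end{equation}
with $0<c_{ij}=c_{ji}\asymp T'^{\,2}$. The $x_i$ range over a compact set of distinct $5$-tuples. Hence linear independence statements about the leading terms survive the errors $o(1)$, uniformly.

The matrices $p_ip_j\tp+p_jp_i\tp$ with $i<j\leq4$ span the symmetric matrices. So the $Z_{kl}$ span a space of dimension at least $6$. By \eqref{eq: identities}, the span $\cY$ of the $Y_{ij}$ has dimension at most $3$. On the other hand, the leading terms of $Y_{12},Y_{13},Y_{23}$ form a basis of $\mathfrak{so}(Q_0)$. Thus $\dim\cY=3$, and $\cY$ is within $o(1)$ of $\mathfrak{so}(Q_0)$.

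The ten points $p_i\wedge p_j$ of the projective plane lie on five distinct lines, four on each. A cubic curve through all of them would contain five lines, so no nonzero cubic form vanishes at all ten. The same is then true of the ten points $Y_{ij}\in\cY$. By \eqref{eq: identities}, $\det$ vanishes identically on $\cY$.

Lemma~\ref{lem: singular} now gives $\cY=\mathfrak{so}(Q_0+w)$, with $\det(Q_0+w)=1$ and $w=o(1)$. Since $\tilde g^{-1}\cY\tilde g$ is spanned by integer matrices, $Q_0+w=\bar P\circ\tilde g^{-1}$ for some $P$. By \eqref{eq: asymp}, $\tr\alpha_{ij}\to+\infty$. So $\alpha_{ij}$ has eigenvalues $1,\nu,\nu^{-1}$ with $\nu>1$, and it is the exponential of a multiple of $Y_{ij}$. In particular $\alpha_{ij}$ preserves $Q_0+w$.

\smallskip
\emph{Step 3: distance and level.}
It follows that $(Q_0+w)\circ\beta_i$ does not depend on $i$. Also $Q_0\circ\beta_i=Q_0+O(\eta')$. Hence $w\circ\beta_i-w\circ\beta_j=O(\eta')$. By \eqref{eq: asymp},
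\[
w\circ\beta_i=T'^{\,2}e^{-2d_i}\bigl(w(p_i)\,p(y_i)p(y_i)\tp+o(\norm w)\bigr).
\]
For $i\neq j$ the matrices $p(y_i)p(y_i)\tp$ and $p(y_j)p(y_j)\tp$ are uniformly independent. So $|w[-x_i]|=|w(p_i)|\ll\eta'T'^{-2}+o(\norm w)$ at five separated points. By \eqref{eq: norm},
\begin{equation}\label{eq: dist}
\norm w\ll\eta'T'^{-2}.
\end{equation}

Let $X_1,X_2,X_3$ be the conjugates of $Y_{12},Y_{13},Y_{23}$ by $\tilde g^{-1}$. They are integer matrices and form a basis of $\mathfrak{so}(P)$. Put $\chi=\tr(X_1X_2X_3)$. Then $\chi\neq0$ and, summing over cyclic permutations,
\[
\sum_{\rm cyc}(X_1)_{ab}\,[X_2,X_3]_{cd}=\chi\bigl(\delta_{ad}\delta_{bc}-(P^{-1})_{ac}P_{bd}\bigr),
\]
where $\delta_{ad}$ is the Kronecker symbol. Indeed, both sides are alternating trilinear in the $X_i$ and covariant under $\mathrm{GL}_3(\mathbb C)$. So it suffices to check the standard basis of $\mathfrak{so}(3)$, for which $\chi=-1$ and the left side is $\delta_{ac}\delta_{bd}-\delta_{ad}\delta_{bc}$.

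The entries $P_{bd}$ have no common factor, so $\chi P^{-1}$ is integral. Therefore $m(P)\leq|\chi|\ll T'^{\,6}\leq T^6$. Together with \eqref{eq: dist} and \eqref{eq: small}, this gives
\[
q_P(g)\ll|I|^{-2}q_P(\tilde g)=|I|^{-2}m(P)\norm w\ll|I|^{-2}\eta'T'^{\,4}\ll T^{-2\vare},
\]
contrary to the hypothesis.
\end{proof}

\subsection*{From a small exceptional set to density}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Write $Q=Q_0\circ g_0$ with $g_0$ bounded. Put $\vare_1=\vare/100$ and $\vare_2=\vare_1/100$. Let $T_0\asymp\delta^{-15-2\vare_1}$ be a power of $2$, and put
\[
T_1=\delta^{1/2}T_0^2,\qquad M=T_0^{6+\vare_2}\ll\delta^{-90-13\vare_1}.
\]
Define $t$ by $T=Ce^tT_0T_1$, where $C$ is a large constant. Then $e^t\asymp T\delta^{89/2+6\vare_1}$, so $t$ is large.

Suppose $q_P(g_0)<e^{-2t}$ for some $P$ with $m(P)\leq M$. Then
\[
m(P)\norm{Q-\bar P}\ll\delta^{-89-12\vare_1}T^{-2},
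\]
and $\norm P\ll M^{2/3}$ by \eqref{eq: level}. So (2) holds.

Otherwise, Proposition~\ref{prop: avoid} provides $g\in\Omega$ with $Q_0\circ g=Q\circ\gamma$ and $\norm\gamma\ll e^t$, to which Proposition~\ref{prop: closing} applies with the parameters $T_0$ and $\vare_2$. We obtain forms $Q\circ\gamma\gamma_r\in\cK=Q_0\circ\Omega$, indexed by at least $T_0/2$ values of $r$, with $\norm{\gamma\gamma_r}\leq Ce^tT_0$.

Suppose that (1) fails for some $s$. Then all these forms lie in $B(T_1)$. Apply Theorem~\ref{thm: cover} with $\vare_1$. Its balls have radii $\rho_i\geq\delta T_1^{-2}=T_0^{-4}$, so
\[
T_0\ll\sum\rho_i\,T_0^{4+2\vare_2}\leq\delta^{-15-\vare_1}\,T_0^{2\vare_2}.
\]
This is false for small $\delta$.
\end{proof}

\section{The remaining statements}\label{sec: rest}

\begin{proof}[Proof of Corollary~\ref{cor}]
The conditions on $\kappa$ are open, so we may rescale to $\det Q=1$. Let $\vare$ be small.

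(1) Some ratio of two entries of $Q$ is an algebraic irrational, and the same holds for $Q^{-1}$. Roth's theorem \cite{Roth} and \eqref{eq: level} give, for $\bar P$ near $Q$,
\[
\norm{Q-\bar P}\gg\min(\norm P,\norm{P^*})^{-2-\vare/100}\gg m(P)^{-1-\vare/200}.
\]
For $T=\delta^{-89/2-\vare}$, part (2) of Theorem~\ref{thm: main} would give $m(P)\leq\delta^{-91}$ and $m(P)\norm{Q-\bar P}\leq\delta^\vare$. This is impossible for small $\delta$.

(2) The distance from $Q$ to $\{\bar P:m(P)\leq M\}$ is positive, by \eqref{eq: level}, and tends to $0$ as $M\to\infty$. So there are arbitrarily large integers $M$ for which some $\bar P_1$ of level $M+1$ is closer to $Q$ than every $\bar P$ of level at most $M$. For the latter, \eqref{eq: sep} gives
\[
m(P)\norm{Q-\bar P}\geq\tfrac12m(P)\norm{\bar P_1-\bar P}\gg M^{-1/2}.
\]
Define $\delta$ by $M=\delta^{-90-\vare}$, and let $T=\delta^{-67-\vare}$. Then $\delta^{-89-\vare}T^{-2}=\delta^{45+\vare}=o(M^{-1/2})$, so part (2) of Theorem~\ref{thm: main} fails. For the last assertion, take $1/68<\kappa<1/67$ and $s=2T^{-\kappa}$.
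\end{proof}

For Theorem~\ref{thm: 58} we follow Watson's method for the least value of an integral form, as refined by Gamburd, Ghosh, Sarnak and Whang \cite[\S2]{GGSW}. We use three known results.
\begin{itemize}
\item[(a)] Let $P$ be an indefinite ternary form which represents $n\neq0$ primitively over every $\Z_p$. If some prime not dividing $2\det P$ divides $n$ to an odd power, then $P$ represents $n$ primitively over $\Z$. Indeed, $n$ is then not a primitive spinor exception \cite{Kn,EHH}, and by Eichler's theorem the spinor genus of $P$ is a single class.
\item[(b)] A quadratic equation in three variables with nonsingular quadratic part and integer coefficients bounded by $X$, if soluble in integers, has a solution of size $O(X^C)$, with $C$ absolute \cite{Di}.
\item[(c)] A nonprincipal character to a squarefree modulus $q$ has sum $\ll_{l,\vare}N^{1-1/l}q^{(l+1)/(4l^2)+\vare}$ over any interval of length at most $N$, for every integer $l\geq1$ \cite{Bu}.
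\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm: 58}]
Apply Theorem~\ref{thm: main} with $\delta=1/R$ and $\vare=1$. We are done unless $\norm{Q-\bar P}\leq R^{90}T^{-2}$ for some $P$ with $R<\norm P\leq R^{61}$. Then $P$ is indefinite, and $D=|\det P|\asymp\norm P^3\gg R^3$. Let $|s|\leq R$. Now let $\vare>0$ be small in terms of $\kappa$, and let $I$ be the interval of length $N=D^{1/8+\vare}$ centered at $s(\det P)^{1/3}$.

The form $P$ has a value $n_2$ not divisible by $4$, and for each odd prime $p$ a value $n_p$ prime to $p$. Let $q\leq D^{1/2}$ be the product of the odd primes with $p^2\mid D$. Consider the integers $n\in I$ such that
\[
n\equiv n_2\pmod{16},\qquad p\nmid n\ \text{ for odd }p\mid D,\qquad\Bigl(\frac np\Bigr)=\Bigl(\frac{n_p}p\Bigr)\ \text{ for }p\mid q .
\]
They are primitively represented over every $\Z_p$. For $p\mid2q$ this is because $n/n_p$ is the square of a unit. For the other $p\mid D$, the form has rank $2$ modulo $p$ and represents all units. For $p\nmid2D$ it contains a hyperbolic plane.

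To count these $n$, expand the conditions by M\"obius inversion and Jacobi symbols modulo divisors of $q$. The main term is $ND^{-o(1)}$. There are $D^{o(1)}$ other terms. Each is $O(1)$, or a nonprincipal character sum over a progression with difference prime to the modulus. Since $N\geq q^{1/4}D^\vare$, (c) with $l$ large bounds these by $ND^{-c}$ for some $c>0$. Only $O(N^{1/2})$ integers in $I$ have the form $\pm k^2$ or $\pm2k^2$. So (a) applies to some $n\in I$, and $P(v_1)=n$ with $v_1$ primitive.

Let $v_2$ be the reduction of $v_1$ modulo $n$. Applying (b) to the equation $P(v_2+nu)=n$, we find $v\equiv v_1\pmod n$ with $P(v)=n$ and $\norm v\leq R^{O(1)}$. A prime dividing $v$ would divide $n$ and hence $v_1$, so $v$ is primitive. If $A$ is large, then $\norm v\leq T$ and
\[
|Q(v)-s|\leq ND^{-1/3}+R^{O(1)}T^{-2}\ll R^{-5/8+3\vare}.\qedhere
\]
\end{proof}

It remains to justify the remarks after Theorem~\ref{thm: 58}. Fix an indefinite $P$, and let $\norm{Q-\bar P}=cT^{-2}$ with $c$ small. The values $Q(v)$ with $\norm v\leq T$ lie within $c$ of $(\det P)^{-1/3}\Z$, so (1) fails for large $R$. The other forms of height at most $R$ stay at distance $\gg R^{-1}$ from $Q$ as $T\to\infty$. Hence $T^{-2}$ cannot be replaced in (2) by a function that decays faster.

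Next let $p$ be a large prime. By (ND), the form $\mathsf x_1^2+p(\mathsf x_2^2-\mathsf x_3^2)$ is equivalent to a form $P$ with $\bar P\in Q_0\circ\Omega$. Thus $\norm P\asymp p^{2/3}$, and all values of $P$ are squares modulo $p$. Take $Q=\bar P$ and $R=\norm P/2$. For large $T$, part (2) fails. Part (1) with exponent $\kappa$ then shows that every real interval of length $Cp^{2(1-\kappa)/3}$ contains an integer which is a square modulo $p$, with $C$ absolute. This is absurd for $\kappa>1$, and the exponent is less than $1/4$ for $\kappa>5/8$.

\end{document}
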